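\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{convention}{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\symp}{Symp}
\DeclareMathOperator{\ham}{Ham}
\newcommand{\item@}[1]{\smallskip\noindent(#1)}

\title{Algebraic families with finite symplectic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

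\begin{document}

\begin{abstract}
We prove that a smooth projective family of varieties of general type and
positive geometric genus is birationally constant if its symplectic monodromy
group is finite. The base is any quasi-projective manifold. The fibres may have
any dimension and need not be minimal. In particular, such a family is
birationally constant when the base is simply connected. The same holds for
fibres of positive geometric genus which have good minimal models. The proof
rests on a separation mechanism for holomorphic sections near a singular fibre.
It also shows that a semistable degeneration with two non-uniruled components
has symplectic monodromy of infinite order.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the symplectic mapping classes which occur as the monodromy
of algebraic families. For families of curves of genus $\geq2$, they are well
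understood. Locally, the monodromy of a degeneration is algebraically finite,
and its Floer homology was computed by Gautschi~\cite{G}, following Seidel's
calculation for a Dehn twist~\cite{S1}. Globally, a family with finite monodromy
group has isomorphic fibres. This follows, for instance, from the Torelli
theorem.

In higher dimensions the Torelli theorem fails: there are non-constant families
of varieties of general type, even of positive geometric genus, with constant
period map~\cite{To}. On the other hand, Seidel showed that symplectic monodromy
is a much finer invariant than smooth monodromy~\cite{S3}, and Floer theory has
since been used to recover delicate local invariants from it~\cite{ML},
\cite{FP}. We show that it also detects the variation of a family.

Let $f:X\to B$ be a smooth projective morphism with connected fibres of
dimension $n\geq1$ onto a connected complex quasi-projective manifold. Let $L$ be
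a polarization, i.e.\ a relatively ample line bundle, and let $\omega$ be a
closed form in the class $c_1(L)$ which is K\"ahler on the fibres. Parallel
transport defines a homomorphism
$$
\pi_1(B)\longrightarrow\symp(F,\omega)/\ham(F,\omega),
$$
where $F$ is a fibre. Its image is the {\bf symplectic monodromy group}. We
write $p_g(F)=\dim H^0(F,K_F)$. A good minimal model is a minimal model with
semiample canonical divisor; every variety of general type has
one~\cite{BCHM}.

\begin{theorem}\label{thm:main}
Assume that the fibres of $f$ have good minimal models, and that $F$, or some
finite \'etale cover of $F$, has $p_g>0$. If the symplectic monodromy group is
finite, then any two fibres of $f$ are birationally equivalent.
\end{theorem}

The base need not be complete, the fibres need not be minimal, and nothing is
assumed about the way the family degenerates at infinity. Birational equivalence
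cannot be replaced by isomorphism, as one sees by blowing up a moving point on a
K3 surface.

The first application does not mention symplectic geometry. A non-constant family
of varieties with good minimal models over $\PP^1$ has at least three singular
fibres~\cite{VZ}, and the base of a family of maximal variation is of log general
type~\cite{CP}, \cite{PS}. Such results do not bound the fundamental group of a
higher-dimensional base from below. L\"u, Sun and Zuo~\cite{LSZ} conjectured that
the base of a family of polarized manifolds with semiample canonical bundle and
quasi-finite moduli map is topologically hyperbolic. In particular, the
normalization of every subvariety of positive dimension should have infinite
fundamental group. This was known in the presence of a Torelli theorem, and for
elliptic surfaces without multiple fibres~\cite{LSZ}.

\begin{cor}\label{cor:pi1}
{\rm (i)} Let the fibres of $f$ be as in Theorem~\ref{thm:main}. If $\pi_1(B)$ is
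finite, then they are all birationally equivalent.

{\rm (ii)} Assume that the fibres are canonically polarized with $p_g>0$, and
that the moduli map is quasi-finite. Then the normalization of every irreducible
subvariety of $B$ of positive dimension has infinite fundamental group.
\end{cor}

For a canonical polarization the monodromy is monotone in the sense used
in~\cite{G}, and one can pass to ordinary symplectic mapping classes.

\begin{cor}\label{cor:mcg}
Let $f$ be a family of canonically polarized manifolds with $p_g>0$ whose fibres
are not all isomorphic, and let $L=K_{X/B}$. Then the image of $\pi_1(B)$ in
$\pi_0\symp(F,\omega)$ is infinite. If the period map is constant, infinitely many
of these mapping classes act trivially on $H^*(F;\mathbb Z)$.
\end{cor}

The main difficulty in the proof of Theorem~\ref{thm:main} lies at the punctures
of the base, where the limit may be very singular. It is resolved by a local
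result which needs no assumption on $p_g$. If a semistable degeneration
$Y\to\Delta$ has Hamiltonian monodromy, it can be closed up to a symplectic
manifold $E$ which maps to $S^2$ with at most one singular fibre; see
Section~\ref{se:cap}.

\begin{theorem}\label{thm:sections}
If some component of the central fibre of $Y$ is not uniruled, then
$$
\sum_A\langle\pt\rangle_A\,T^{\omega(A)}\neq0 .
$$
Here $A$ runs over the classes in $H_2(E)$ of degree one over $S^2$, and
$\langle\pt\rangle_A$ is the genus zero Gromov--Witten invariant with one point
constraint.
\end{theorem}

As a consequence, we obtain an analogue in every dimension of the fact that a
separating Dehn twist has infinite order.

\begin{cor}\label{cor:two}
If the central fibre of a projective semistable degeneration has two components
which are not uniruled, then its monodromy has infinite order in
$\symp(F,\omega)/\ham(F,\omega)$.
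\end{cor}

We do not know whether the assumption on $p_g$ in Theorem~\ref{thm:main} can be
removed. Nor do we obtain the exponential growth which is also part of the
conjecture in~\cite{LSZ}.

The paper is organized as follows. Section~\ref{se:gw} collects the facts on
monodromy and Gromov--Witten invariants that we use. In Section~\ref{se:cap} we
construct $E$. Section~\ref{se:sep} contains the separation mechanism and the
proof of Theorem~\ref{thm:sections}. In Section~\ref{se:forms} we combine this
theorem with the associativity of the quantum product, to show that the relative
canonical class pairs to zero with $\Omega\wedge\overline\Omega$ for a suitable
holomorphic $n$-form $\Omega$. In Section~\ref{se:proof} this is played against
Kawamata's positivity theorem.

When the central fibre is smooth, Theorem~\ref{thm:sections} goes back to the
invertibility of the Seidel element~\cite{S2}, \cite{LMP}, \cite{M1}; compare
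McDuff's results on the Seidel elements of non-uniruled manifolds and the
invariants of Hamiltonian loops~\cite{M2}, \cite{M3}. We follow the usual proof of
invertibility, which glues a fibration to its mirror image. What is new is that the
gluing takes place along the singular fibre, although the mirror image of that fibre
has no symplectic filling at our disposal. The separation argument is inspired by
the one for connecting orbits in \cite{S1} and \cite[Section~4]{G}. Pieloch~\cite{Pi} has
produced sections of algebraic families over $\PP^1$ by Floer theory. Holomorphic
forms were used to constrain Gromov--Witten invariants by Lee and
Parker~\cite{LP}.

\section{Monodromy and Gromov--Witten invariants}\label{se:gw}

Cohomology has complex coefficients. Let $X\to S$ be a smooth bundle with closed
fibres, and $\omega$ a closed 2-form on $X$ which is symplectic on the fibres.

\begin{definition}
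A {\bf flat trivialization} is a bundle isomorphism $X\cong S\times F$ which is
symplectic on each fibre and identifies $[\omega]$ with $\pr^*[\omega_F]$.
\end{definition}

Over a circle, a flat trivialization exists if and only if the holonomy is
Hamiltonian. This is the description of $\ham$ by the flux
homomorphism~\cite[Chapter~10]{MS}. If $S$ is a surface which retracts onto a
graph, a flat trivialization therefore exists if and only if the symplectic
monodromy group is trivial. By Moser's theorem, the monodromy group of a projective
family depends only on $L$, and it is unchanged if $L$ is replaced by a power.

Let $P\to S$ be a pseudo-holomorphic map from an almost complex manifold to a
Riemann sphere. A {\bf stable section} is a genus zero stable map to $P$ of degree
one over $S$. It consists of a section, the main component, together with trees of
spheres in the fibres. Its vertical Chern number is its Chern number minus $2$.
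Given a closed 2-form $\omega$ on $P$ and a point $p\in P$, we denote by
$$
N(P,p;a)
$$
the virtual number of stable sections $u$ with one marked point, mapped to $p$,
which have $\omega(u)=a$ and vertical Chern number $0$. The last condition makes the
virtual dimension zero.

We use the virtual fundamental class in genus zero; see \cite{FO}, \cite{Pa},
\cite{HS}, \cite{Hi}. The properties we need are the following.

\smallskip\noindent(Axioms)
Let $(M,J)$ be closed and tamed by a symplectic form. The virtual class of the space
of stable maps in class $A$ is a linear functional on the \v Cech cohomology of that
space. The invariant $\langle a_1,\dots,a_k\rangle_A$ is its value on
$\ev_1^*a_1\cdots\ev_k^*a_k$. These invariants are deformation invariant and satisfy
the dimension, fundamental class, divisor and splitting axioms. In particular, the
quantum product is associative.

\smallskip\noindent(Locality)
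The virtual number $N(P,p;a)$ is built from Kuranishi charts around the curves which
it counts. It is thus defined for any tamed $P$, closed or not, as soon as the space
of these curves is compact. It does not change if $P$ is replaced by an open subset
containing the curves. For closed $P$ it is the sum of the corresponding invariants
$\langle\pt\rangle_A$.

\smallskip
For the last property, let $\Bc\subset\PP^1\times\PP^1\times\C$ be the closure of
$\{xy=\e\}$. This is a smooth surface. Its fibre $S_\e$ over $\e\ne0$ is a sphere, and
$S_0$ is the union of $S_+=\{y=0\}$ and $S_-=\{x=0\}$.

\smallskip\noindent(Gluing)
Let $P\to\Bc$ be a pseudo-holomorphic submersion, where $P$ is tamed, and let $\omega$
be a closed 2-form on $P$. Write $P_\e,P_\pm$ for the parts over $S_\e,S_\pm$. Let
$p_\e\in P$, $0\le\e\le\e_0$, be a path over the points $x=y=\sqrt\e$. Assume that no
non-constant sphere in the fibre over the node passes through $p_0$. Assume also that
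the space of all pairs $(\e,u)$ is compact, where $u$ is a stable map through $p_\e$
which has degree one over each component of $S_\e$, vertical Chern number $0$, and
$\omega(u)=0$. Then
\begin{equation}\label{eq:gluing}
N(P_{\e_0},p_{\e_0};0)=\sum_a N(P_+,p_0;a)\,N(P_-,p_0;-a).
\end{equation}
The sum is over those $a$ for which both spaces of curves are non-empty.

\smallskip
This is the degeneration formula behind the composition law for Seidel's
map~\cite[Section~2.3]{M1}, \cite{AMS}. It is usually stated for closed fibres, where
compactness is automatic. Since we need open fibres, we recall why compactness is
enough. The one-pointed stable maps to $\Bc$ in the class of $S_\e$ are unobstructed
and are parametrized by $\Bc$ itself. So the obstruction spaces for curves in $P$ can
be chosen vertical, and large enough for the evaluation map to $P$ to be submersive.
The curves through the path $p_\e$ then form a compact cobordism of virtual dimension
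one. At $\e_0$ its charts restrict to charts for $P_{\e_0}$. At $\e=0$ the marked point
lies on a constant component which joins a stable section of $P_+$ to one of $P_-$.
The gluing parameters at its two nodes correspond to the coordinates $x,y$, so the
charts restrict to product charts. The virtual class of a product is the product of
the virtual classes~\cite[Section~6]{Pa}. If the two vertical Chern numbers are $k$ and
$-k$ with $k\neq0$, one factor has negative virtual dimension and the contribution
vanishes. This gives \eqref{eq:gluing}.

\section{Closing up a degeneration}\label{se:cap}

Let $\Delta=\{|t|\le1\}$. By a {\bf semistable degeneration} we mean a projective
morphism $\pi:Y\to\Delta$ from a K\"ahler manifold $(Y,\omega)$ of dimension $n+1$,
defined over a neighbourhood of $\Delta$, with connected fibres and smooth away from
$t=0$, such that the central fibre $Y^0$ is a reduced divisor with simple normal
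crossings. We allow $Y^0$ to be smooth.

Assume that a flat trivialization is given over $\p\Delta$, and extend it to a collar.
Let $\Delta'=\{|t|\geq1\}\subset S^2$ and set
$$
E=Y\cup(\Delta'\times F),\qquad\pi:E\to S^2 .
$$
Over the collar, $\omega=\pr^*\omega_F+d\lambda$ for a 1-form $\lambda$ which is closed
on each fibre. Multiplying $\lambda$ by a cut-off function of $t$, we extend $\omega$ to
a closed form on $E$ which is symplectic on the smooth fibres.

Let $E^\circ\subset E$ be the set of regular points of $\pi$. On $E^\circ$, the
$\omega$-orthogonal complement of the vertical bundle is a connection. Extend the
complex structure of the fibres of $Y$ to compatible almost complex structures on all
fibres of $E$, and lift the complex structure of $S^2$ to the horizontal spaces. On $Y$
this reproduces the given complex structure. We obtain an almost complex structure $J$
on $E$ for which $\pi$ is holomorphic. If $\tau$ is an area form on $S^2$, then
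$\omega+\kappa\pi^*\tau$ is symplectic and compatible with $J$ for large $\kappa$.

On the horizontal spaces we have $\omega=\varrho\cdot\pi^*\tau$, for a function
$\varrho:E^\circ\to\R$. Set $\theta=1/(n+1)$.

\begin{lemma}\label{le:est}
There is a constant $C$ such that the horizontal lift of a tangent vector $v$ at
$t\in\Delta\setminus\{0\}$ has length at most $C|t|^{\theta-1}|v|$. Moreover,
$$
C_0:=\int_{S^2\setminus\{0\}}\Big(\max_{\pi^{-1}(t)}|\varrho|\Big)\,\tau<\infty .
$$
\end{lemma}

\begin{proof}
Near a point of $Y^0$ there are coordinates in which $\pi=z_0\cdots z_k$, with
$k\le n$. There $|d\pi|$ is bounded below by a constant times $|\pi|/\min|z_i|$, hence
by a constant times $|\pi|^{1-\theta}$. The horizontal lift of $v$ has length
$|v|/|d\pi|$. This gives the first claim, and also $|\varrho|=O(|t|^{2\theta-2})$, which
is integrable.
\end{proof}

\section{Separation of sections}\label{se:sep}

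In this section we prove Theorem~\ref{thm:sections}. Fix a very general point $z$ of a
non-uniruled component of $Y^0$. Then $z\in E^\circ$, and no rational curve of $Y$ passes
through $z$.

We double $E$ by means of the smooth map
$$
g:\Bc\longrightarrow S^2,\qquad g(x,y)=x+\bar y .
$$
Let $P=g^*E^\circ\to\Bc$. It inherits from $E^\circ$ a closed form $\omega$, a connection
and almost complex structures on the fibres. Lifting the complex structure of $\Bc$ to
the horizontal spaces makes $P$ an almost complex manifold. We have $P_+=E^\circ$, and
$P_-$ is its mirror image. For real $\e>0$,
$$
|g|=|x|+|y|\geq2\sqrt\e\quad\text{on }S_\e ,
$$
and $g|S_\e$ is at most two-to-one. In particular, $P_\e$ is a closed manifold.

\begin{convention}
In this section $S$ stands for $S_+$, $S_-$, or $S_\e$ with $0<\e<1/4$. We regard a stable
section over $S$ as a map to $E$. Over $S_+$ we admit all stable sections of $E$, even
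those whose bubbles leave $E^\circ$. The {\bf neck} is $S(r)=\{|x|\le r,\ |y|\le r\}$. We
use cylindrical coordinates $x=e^{s+i\vartheta}$ on it, or $y=e^{s+i\vartheta}$ in the case
of $S_-$.
\end{convention}

The main component of a stable section $u$ has complex linear vertical derivative $d^vu$.
The {\bf vertical energy} $\Ec(u)$ is the sum of $\frac12\int|d^vu|^2$ and the areas of the
bubbles. It equals $\omega(u)-\int\varrho(u)\,g^*\tau$, so that
\begin{equation}\label{eq:energy}
0\le\Ec(u)\le\omega(u)+
\begin{cases}C_0&\text{if }S=S_\pm,\\ 2C_0&\text{if }S=S_\e.\end{cases}
\end{equation}

\begin{prop}[Separation]\label{prop:sep}
There are neighbourhoods $U'\subset U$ of $z$, with $\overline U\subset E^\circ$, and a
number $r>0$ with the following property. Let $u$ be a stable section over $S$ with
$\Ec(u)\le2C_0$. If the part of $u$ over $S(r)$ meets $U'$, then that part is contained in
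$U$.
\end{prop}

\begin{proof}
On $S(1/2)$ we have $|g|\le1$, and $|dg|\le2|g|$ in the cylindrical metric. By
Lemma~\ref{le:est}, the horizontal part of the derivative of the main component is
$O(|g|^\theta)$. Viewed as a map to $Y$, the main component therefore satisfies
\begin{equation}\label{eq:dbar}
|\bar\p u|\le C_1|g|^\theta,\qquad\tfrac12\int_{S(1/2)}|du|^2\le C_2 ,
\end{equation}
with constants independent of $S$ and $u$. For the second inequality, note that
$|g|^{2\theta}\le|x|^{2\theta}+|y|^{2\theta}$. We take $C_2\geq2C_0$.

By Gromov compactness, the union of the non-constant holomorphic spheres of area $\le C_2$
in $Y$ is closed. It does not contain $z$. Choose holomorphic coordinates centred at $z$,
with balls $B_\rho$, and choose $\eta>0$ such that $\overline B_{6\eta}$ lies in $E^\circ$
and misses this union. Set $U=B_{6\eta}$ and $U'=B_\eta$. No non-constant bubble of $u$
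meets $U$. Hence a bubble tree which meets $U$ is constant, and it suffices to consider the
main component.

\smallskip\noindent{\it Claim 1. If $r$ is small, $w\in S(r)$ and
$u(w)\in\overline B_{5\eta}$, then $u$ maps the circle $\{s=s(w)\}$ into the $\eta$-ball
around $u(w)$.}

\smallskip
Otherwise there are counterexamples $(u_k,w_k)$ with $r_k\to0$. Translate the cylinder so
that $s(w_k)=0$. We obtain maps $u_k:[-R_k,R_k]\times S^1\to Y$ with $R_k\to\infty$ and with
energy $\le C_2$. By \eqref{eq:dbar}, $\bar\p u_k\to0$ uniformly on compact sets.

Extend $\bar\p u_k$ from the graph of $u_k$ to an inhomogeneous term on the product of the
cylinder with $Y$, without increasing its norm. The graphs become holomorphic for almost
complex structures which converge to the product structure in $C^0_{\rm loc}$. Gromov's
compactness theorem holds for $C^0$-convergent structures~\cite[Theorem~1]{IS}. So a
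subsequence converges to a holomorphic map $\R\times S^1\to Y$ with finitely many bubble
trees attached, of total area $\le C_2$. The main component extends to a sphere.

The image of the limit is thus a connected union of holomorphic spheres of area $\le C_2$,
and it meets $\overline B_{5\eta}$. By the choice of $\eta$ it is a point. Hence the diameter
of $u_k(\{0\}\times S^1)$ tends to zero, which is a contradiction.

\smallskip\noindent{\it Claim 2. Let $I\times S^1\subset S(r)$ be a cylinder which $u$ maps
into $U$, and let $m(s)\in\C^{n+1}$ be the mean value of $u(s,\cdot)$. If $r$ is small, then
$|m(s)-m(s')|\le\eta$ for all $s,s'\in I$.}

\smallskip
Indeed, $m'(s)$ is the mean value of $\p_su+i\p_\vartheta u$. By \eqref{eq:dbar}, $|m'(s)|$ is
bounded by a constant times $|x|^\theta+|y|^\theta$. The integral of this over the neck is
$O(r^\theta)$.

\smallskip
Now let $u(w_0)\in U'$ with $w_0\in S(r)$. By continuity we may assume that $w_0$ is not the
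node. By Claim~1, the circle through $w_0$ is mapped into $B_{2\eta}$. Let $I$ be the maximal
interval around $s(w_0)$ whose circles lie in $S(r)$ and are mapped into
$\overline B_{5\eta}$. By Claim~2, $m(s)\in\overline B_{3\eta}$ for $s\in I$. By Claim~1, every
point of such a circle is mapped to within $\eta$ of $m(s)$, hence into $\overline B_{4\eta}$.
So $I$ is both open and closed in the interval which parametrizes the neck, and the whole neck
is mapped into $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sections}]
Choose a path $p_\e\in P$ over the points $x=y=\sqrt\e$, $0\le\e\le\e_0$, whose image in $E$
starts at $z$ and stays in $U'$. We take $\e_0<r^2$. Let $u$ be a stable map through $p_\e$ as
in (Gluing), so that $\omega(u)=0$.

If $\e>0$, then $\Ec(u)\le2C_0$ by \eqref{eq:energy}. If $\e=0$, all components of $u$ over the
node are constant, because no rational curve passes through $z$. So $u$ consists of two stable
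sections $u_\pm$ through $z$. By \eqref{eq:energy}, $|\omega(u_\pm)|\le C_0$ and
$\Ec(u_\pm)\le2C_0$. In both cases Proposition~\ref{prop:sep} applies. Outside the neck we have
$|g|>r$. Hence the image of $u$ lies in the compact set
$$
K=\overline U\cup\pi^{-1}\{|t|\geq r\}\subset E^\circ .
$$

Let $O\subset E^\circ$ be a relatively compact open neighbourhood of $K$, and let $P'\subset P$
be the part of its preimage which lies over $|\e|<1$. On $P'$ the curvature is bounded.
Therefore $\omega$ plus a large multiple of a K\"ahler form of $\Bc$ tames the almost complex
structure. The maps $u$ have bounded area and stay in a compact subset of $P'$. By Gromov
compactness they form a compact space, and \eqref{eq:gluing} holds for $P'$.

By (Locality), the left hand side of \eqref{eq:gluing} is a Gromov--Witten invariant of the closed
manifold $P_{\e_0}$. The image of $g|S_{\e_0}$ lies in the disc
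$\{|t|\geq2\sqrt{\e_0}\}\subset S^2$, over which $E$ is a trivial symplectic fibration. Hence
$P_{\e_0}$ is deformation equivalent to $S^2\times F$, with $[\omega]=\pr^*[\omega_F]$. For the
product structure, the only stable section through a given point with $\omega(u)=0$ is the
constant one, and it is regular. So the left hand side is $1$.

It follows that $N(P'_+,z;a)\neq0$ for some $a\le C_0$. By \eqref{eq:energy} and
Proposition~\ref{prop:sep}, every stable section of $E$ through $z$ with $\omega(u)=a$ lies in
$K$. By (Locality) again, $N(P'_+,z;a)$ is the coefficient of $T^a$ in
$\sum_A\langle\pt\rangle_AT^{\omega(A)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Suppose that the monodromy has finite order $m$. Pull the family back by $t\mapsto t^m$ and apply
semistable reduction~\cite{KKMS}. The modification is projective and does not affect the smooth
points of the central fibre, and a power of the polarization extends to the new model. So we may
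assume that the monodromy is Hamiltonian, and that $Y^0$ still has two non-uniruled components
$V_1,V_2$.

By Theorem~\ref{thm:sections} there is a class $A$ with $\langle\pt\rangle_A\ne0$. It is represented
by a stable section through every point of $E$. Take such a section through a very general point of
$V_i$. It has no non-constant component in $Y^0$, and its main component meets $Y^0$ once,
transversally, at that point. For $i=1$ this gives $A\cdot V_1=1$, and for $i=2$ it gives
$A\cdot V_1=0$. This is a contradiction.
\end{proof}

\section{Holomorphic forms}\label{se:forms}

Throughout this section, $W\to\Cb$ is a semistable morphism with connected fibres from a projective
manifold of dimension $n+1$ onto a smooth projective curve, and $\omega$ is a K\"ahler form on $W$. We
assume that the smooth fibre $F$ has $p_g>0$, and that the symplectic monodromy is trivial over the
complement of a non-empty finite set which contains the singular values.

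\begin{prop}[Degree zero]\label{prop:degree}
There is a holomorphic $n$-form $\Omega$ on $W$, with $\Omega|F\neq0$, such that
$$
\int_Wc_1(K_{W/\Cb})\wedge\Omega\wedge\overline\Omega=0 .
$$
\end{prop}

We split this integral into local contributions. Let $\Delta_1,\dots,\Delta_k$ be disjoint discs
centred at the points of the finite set, and let $C^\circ$ be the complement of their interiors. Fix a
flat trivialization over $C^\circ$. Let $Y_j$ be the part of $W$ over $\Delta_j$, and let
$E_j=Y_j\cup(\Delta_j'\times F)$ be the manifold constructed in Section~\ref{se:cap}.

We use two results of Deligne.

\smallskip\noindent(Invariant cycles)
The restriction $H^*(W)\to H^*(F)$ is a morphism of Hodge structures whose image is the monodromy
invariant part~\cite[Th\'eor\`eme~4.1.1]{D2}. In our situation it is therefore onto.

\smallskip\noindent(Weights)
A class in $H^*(W)$ vanishes on a closed algebraic subset if it vanishes on a resolution of that
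subset~\cite[Proposition~8.2.7]{D3}.

\smallskip
The proof of the first lemma is a variant of an argument of Blanchard~\cite{Bl}.

\begin{lemma}\label{le:boundary}
The image of $H^*(Y_j)\to H^*(\p\Delta_j\times F)$ is $\pr^*H^*(F)$.
\end{lemma}

\begin{proof}
By Poincar\'e--Lefschetz duality, the image has half the dimension of $H^*(\p\Delta_j\times F)$, that
is, the dimension of $H^*(F)$. By (Invariant cycles) it maps onto $H^*(F)$, hence isomorphically. Since
it is a subring, it consists of the classes $a+[d\vartheta]\cup\delta a$, where $\delta$ is a derivation
of $H^*(F)$ of degree $-1$. We have $\delta[\omega]=0$, because the trivialization is flat.

If $a\in H^q(F)$ is primitive, then $\omega^{n-q+1}a=0$, and so $\omega^{n-q+1}\delta a=0$. Since
$\delta a$ has degree $q-1$, the hard Lefschetz theorem gives $\delta a=0$. Hence $\delta=0$.
\end{proof}

In particular, every class on $Y_j$ extends to $E_j$, and $H^*(E_j)\to H^*(F)$ is onto.

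\begin{lemma}\label{le:uniruled}
Let $\Omega$ be a holomorphic $n$-form on $W$.

{\rm (i)} For every $a>0$, the class $[\Omega]$ vanishes on the union $\Sigma_a$ of all rational curves of
area $\le a$ in the fibres of $W$.

{\rm (ii)} The class $c_1(K_{W/\Cb})\cup[\Omega]$ vanishes on each $Y_j$.

{\rm (iii)} If $\Omega|F\ne0$, then the central fibre of each $Y_j$ has a component which is not uniruled.
\end{lemma}

\begin{proof}
(i) The set $\Sigma_a$ is closed and algebraic, and its irreducible components are uniruled. Since
$p_g(F)>0$, the fibre $F$ is not uniruled, so these components have dimension $\le n$. Their resolutions
therefore carry no non-zero holomorphic $n$-forms. Now apply (Weights).

(ii) The class has type $(n+1,1)$, so it vanishes on every component of the central fibre. By (Weights) it
vanishes on the central fibre, onto which $Y_j$ retracts.

(iii) The integral of $\Omega\wedge\overline\Omega$ over $F$ is non-zero, and it is the sum of the integrals
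over the components of the central fibre. So one of these has $p_g>0$.
\end{proof}

Fix $j$ and write $E=E_j$. Let $\Phi\in H^2(E)$ be the class of a fibre, and set $c=c_1(TE)-2\Phi$. On $Y_j$
the class $c$ restricts to $-c_1(K_{W/\Cb})$.

\begin{lemma}[Local vanishing]\label{le:local}
Let $\alpha,\beta\in H^n(E)$. Assume that $\alpha|Y_j$ is the restriction of a class in $H^{n,0}(W)$, and that
$\beta|Y_j$ is the restriction of a class in $H^{0,n}(W)$. Then $\int_Ec\,\alpha\,\beta=0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the Novikov field over $\C$ in the variable $T$, and let $R=H^*(E;\Lambda)$. Juxtaposition
denotes the cup product. In the quantum product we give a class $A$ the weight $T^{\omega(A)}Q^{\Phi(A)}$.
Since $\pi$ is holomorphic, only classes with $\Phi(A)\geq0$ contribute. Working modulo $Q^2$, we write
$$
a*b=a\circ b+Q\,(a\bullet b).
$$
Both $*$ and $\circ$ are associative and graded commutative, and $\int a*b=\int ab$. The divisor axiom gives
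$\Phi\circ a=\Phi a$. As $\Phi^2=0$, it follows that
$$
\Phi*\Phi=Q\sigma,\qquad\text{where }\sigma=\Phi\bullet\Phi\in H^{\rm even}(E;\Lambda).
$$
The component of $\sigma$ in degree zero is $\sum_{\Phi(A)=1}\langle\pt\rangle_AT^{\omega(A)}$. By
(Invariant cycles), $W$ has a holomorphic $n$-form which is non-zero on $F$. So this component is non-zero, by
Lemma~\ref{le:uniruled}(iii) and Theorem~\ref{thm:sections}. Hence $\sigma$ is invertible for the cup product.
Let $\gamma=\beta\sigma^{-1}$, and let $\gamma_d$, $d\geq0$, be its component of degree $n+2d$.

\smallskip\noindent{\it Claim 1. If $a$ lies in the cup product ideal generated by $\alpha$ and $\beta$, then
$a\circ b-ab\in\Phi R$ for all $b\in R$. Moreover, $c\circ\alpha\in\Phi R$.}

\smallskip
Let $\iota:F\to E$ be the inclusion of a fibre over $\Delta_j'$. Since $\iota^*$ is onto, $\Phi R$ is the image of
$\iota_*$. By Poincar\'e duality, this is the annihilator of $\ker\iota^*$. So let $w\in\ker\iota^*$. Then $w$
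vanishes on $\Delta_j'\times F$.

Let $A\ne0$ be a class with $\Phi(A)=0$. Every stable map in class $A$ lies in a fibre. The moduli space is
therefore the union of two closed subsets $\M$ and $\M'$, formed by the curves over $\Delta_j$ and over
$\Delta_j'$. The class $\ev_1^*a$ vanishes on $\M$, by Lemma~\ref{le:uniruled}(i) and its complex conjugate. The
class $\ev_3^*w$ vanishes on $\M'$. Hence their product vanishes, and $\langle a,b,w\rangle_A=0$. This proves the
first assertion.

In the same way, $c\alpha$ vanishes on $Y_j$ by Lemma~\ref{le:uniruled}(ii), so $\int c\alpha w=0$. Thus
$c\alpha\in\Phi R$, and the second assertion follows from the first.

\smallskip
As a consequence, $\Phi(a\circ b)=\Phi ab$ for $a$ as in Claim~1. For reasons of Hodge type, $c\alpha$ and $c\beta$
vanish on $F$. Hence
\begin{equation}\label{eq:killed}
c\circ(\Phi\alpha)=\Phi c\alpha=0,\qquad c\circ(\Phi\gamma)=\Phi c\gamma=0 .
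\end{equation}
We now compute in two ways the coefficient $\mathcal I$ of $Q$ in $\int\Phi*\Phi*c*\alpha*\gamma$.

\smallskip\noindent{\it Claim 2. $\mathcal I=\int(c\circ\alpha)\beta$.}

\smallskip
Write $c\circ\alpha=\Phi\alpha'$. Using $\Phi*\Phi=Q\sigma$ and Claim~1, we find
$$
\mathcal I=\int(\Phi\alpha')\circ\gamma\circ\sigma
=\int\alpha'\,\Phi\,(\gamma\circ\sigma)
=\int\alpha'\,\Phi\,\gamma\sigma
=\int(c\circ\alpha)\beta .
$$

\smallskip\noindent{\it Claim 3. $\mathcal I=0$.}

\smallskip
Group the factors as $c*(\Phi*\alpha)*(\Phi*\gamma)$. The terms which contain $\Phi\bullet\alpha$ or
$\Phi\bullet\gamma$ vanish by \eqref{eq:killed}. What remains is
$$
\mathcal I=\sum_{d\geq0}\ \sum_{\Phi(A)=1}\langle c,\Phi\alpha,\Phi\gamma_d\rangle_A\,T^{\omega(A)} .
$$
The three insertions have total degree $2n+6+2d$, and the virtual dimension is $2n+6+2c(A)$. So only classes with
$c(A)=d$ contribute. By the divisor axiom,
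$$
\mathcal I=\sum_{d\geq0}d\cdot\mathcal I_d,\qquad
\mathcal I_d=\sum_{\Phi(A)=1}\langle\Phi,\Phi\alpha,\Phi\gamma_d\rangle_A\,T^{\omega(A)} .
$$
Since $\Phi\circ(\Phi\alpha)=\Phi\circ(\Phi\gamma_d)=0$, the same grouping shows that $\mathcal I_d$ is the
coefficient of $Q$ in $\int\Phi*\Phi*\Phi*\alpha*\gamma_d$. Therefore
$$
\mathcal I_d=\int\sigma\circ\Phi\circ\alpha\circ\gamma_d=\int\sigma\,\Phi\,\alpha\,\gamma_d .
$$
For $d>0$ the class $\Phi\alpha\gamma_d$ has degree greater than $2n+2$, so $\mathcal I_d=0$. This proves Claim~3.

\smallskip
We conclude that $\int(c\circ\alpha)\beta=0$. Non-constant curves in the fibres have positive area, so the
coefficient of $T^0$ in this expression is $\int c\alpha\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
Let $\widehat C=C^\circ\cup\Delta_1'\cup\dots\cup\Delta_k'$, a closed surface oriented like $C^\circ$. Form the space
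$$
Z=W\cup\bigcup_j(\Delta_j'\times F)=(\widehat C\times F)\cup\bigcup_jY_j ,
$$
in which all pieces are attached along the hypersurfaces $\p\Delta_j\times F$. In $H_{2n+2}(Z)$ we have
\begin{equation}\label{eq:cycles}
[W]=[\widehat C\times F]+\sum_j[E_j].
\end{equation}
The line bundle $K_{W/\Cb}^{-1}$ extends over the pieces $\Delta_j'\times F$ as the determinant of the vertical tangent
bundle. Let $c\in H^2(Z)$ be the first Chern class of this extension. It restricts to the class $c$ of
Lemma~\ref{le:local} on each $E_j$. It restricts to $\pr^*c_1(F)$ on $\widehat C\times F$, because the space of
compatible almost complex structures on $F$ is contractible.

By (Invariant cycles), there is a class $\Omega_0\in H^{n,0}(W)$ with $\Omega_0|F\ne0$. By Lemma~\ref{le:boundary} and
the Mayer--Vietoris sequence, there is a class $\alpha\in H^n(Z)$ which restricts to $\Omega_0$ on each $Y_j$ and to
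$\pr^*(\Omega_0|F)$ on $\widehat C\times F$. Let $\Omega$ be the holomorphic form which represents the
$(n,0)$-component of $\alpha|W$. Then $\Omega|F=\Omega_0|F\neq0$. By Lemma~\ref{le:boundary} again,
$[\overline\Omega]$ extends to a class $\beta\in H^n(Z)$.

Evaluate $c\alpha\beta$ on \eqref{eq:cycles}. On $\widehat C\times F$, the class $c\alpha$ is pulled back from a class of
type $(n+1,1)$ on $F$, so it is zero. The integrals over the $E_j$ vanish by Lemma~\ref{le:local}. Hence
$\int_Wc\alpha\beta=0$. Since $c\beta$ has type $(1,n+1)$ on $W$, only the $(n,0)$-component of $\alpha$ contributes to
this integral. This is the assertion.
\end{proof}

\section{Birational constancy}\label{se:proof}

Besides Proposition~\ref{prop:degree}, we need the following two results from birational geometry.

\smallskip\noindent(Positivity)
Let $h:V\to\Cb$ be a morphism with connected fibres from a projective manifold onto a curve, whose geometric generic
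fibre has a good minimal model. If $V$ does not become birational to a product after any finite base change, then
$\deg h_*\mathcal O(mK_{V/\Cb})>0$ for some $m>0$. This is Kawamata's theorem~\cite[Theorem~1.1]{Ka}.

\smallskip\noindent(Specialization)
If two smooth projective families over a smooth connected curve have birational generic fibres, then their fibres over
every point are birational~\cite[Theorem~1]{KT}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given two points of $B$, choose a smooth connected affine curve $C\to B$ whose image contains both. After replacing $C$
by a finite cover, the symplectic monodromy of $X_C\to C$ is trivial. So $X_C$ has a flat trivialization
$X_C\cong C\times F$.

Let $\widetilde F\to F$ be a connected finite \'etale cover with $p_g(\widetilde F)>0$. By the Riemann existence theorem,
the covering $C\times\widetilde F$ of $X_C$ is algebraic. It is a smooth projective family over $C$, and the lifted
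trivialization is flat for the pulled back polarization. After a further finite base change, this family has a semistable
compactification $W\to\Cb$, obtained by projective modifications over the punctures~\cite{KKMS}. A power of the
polarization extends to an ample line bundle on $W$. Thus Proposition~\ref{prop:degree} applies to $W$. Let $\Omega$ be the
form which it provides.

Let $h:V\to\Cb$ be any smooth projective compactification of $X_C$. Suppose that $V$ does not become birational to a product
after any finite base change. By (Positivity), $h_*\mathcal O(mK_{V/\Cb})$ has positive degree for some $m$. The first step
$\mathcal G$ of its Harder--Narasimhan filtration is semistable of positive slope, hence ample. So
$\mathrm{Sym}^\ell\mathcal G\otimes\mathcal O(-b)$ is globally generated for $b\in C$ and large $\ell$. The multiplication map
$\mathrm{Sym}^\ell\mathcal G\to h_*\mathcal O(\ell mK_{V/\Cb})$ is non-zero. Therefore $\ell mK_{V/\Cb}-F$ has a non-zero
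section.

Pull this section back by the generically finite rational map $W\dashrightarrow V$ over $\Cb$. We obtain an effective divisor
$D\sim\ell mK_{W/\Cb}-\widetilde F$ on $W$. The closed form $\mu=i^{n^2}\Omega\wedge\overline\Omega$ is non-negative on every
$n$-dimensional subvariety, and its integral over $\widetilde F$ is positive. By Proposition~\ref{prop:degree},
$$
0\le\int_D\mu=\ell m\int_Wc_1(K_{W/\Cb})\wedge\mu-\int_{\widetilde F}\mu=-\int_{\widetilde F}\mu<0 .
$$
This is a contradiction. Hence $X_C$ is birational to a product after a finite base change. By (Specialization), all its fibres
are birationally equivalent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pi1}]
Part (i) is immediate. For (ii), let $B'$ be a resolution of the subvariety. The monodromy of the family over $B'$ factors
through the fundamental group of the normalization. If that group were finite, all fibres over the subvariety would be
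birational. Birational canonically polarized manifolds are isomorphic, so this contradicts the quasi-finiteness of the moduli
map.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mcg}]
Consider a loop in $B$ whose monodromy is symplectically isotopic to the identity. The family over this loop has a trivialization
which is symplectic on the fibres. The class $[\omega]$ is minus the first Chern class of the vertical tangent bundle, so it is
pulled back from $F$, and the trivialization is flat. Hence the symplectic monodromy group is isomorphic to its image in
$\pi_0\symp(F,\omega)$. It is infinite by Theorem~\ref{thm:main}.

If the period map is constant, the monodromy on $H^*(F;\mathbb Z)$ preserves the Hodge metric and is therefore finite. So a subgroup
of finite index acts trivially.
\end{proof}

\begin{remark}
Good minimal models enter only through (Positivity). Without them, the argument still shows that $K_{W/\Cb}-\e F$ is not
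pseudo-effective for any $\e>0$, in the situation of Section~\ref{se:forms}. The assumption $p_g>0$ is used in an essential way in
Lemma~\ref{le:local}. It supplies a cohomology class which is killed by the canonical class and is invisible to rational curves,
including those in the singular fibres.
\end{remark}

\end{document}
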